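\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,times}

\def\SAT{\textsc{\#Sat}}
\def\BIS{\textsc{\#BIS}}
\def\nHom#1{\textsc{\#HomsTo}(#1)}
\def\bqcol{\textsc{\#Bipartite }q\textsc{-Col}}
\def\Ent{\mathop{\mathrm{Ent}}\nolimits}
\def\Ex{\mathbb{E}}
\def\nb{\mathcal{N}}
\def\bh{\mathbf{h}}
\def\ip#1#2{\langle #1,#2\rangle}
\let\eps=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\title[Almost every tree, and the hexagon]{Approximately Counting Homomorphisms to Almost Every Tree, and to the Hexagon, is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goldberg and Jerrum proved that approximately counting \emph{weighted} homomorphisms to a tree $H$ is $\SAT$-equivalent whenever $H$ contains a certain seven-vertex tree $J_3$. They found a 58-vertex tree for which the weights can be dropped, and asked whether they always can. We show that they can be dropped for almost every tree. In fact, for almost every tree it is NP-hard to approximate the number of homomorphisms from an $n$-vertex graph within a factor $e^{cn}$, for some $c>0$. The same holds for a tree with 14 vertices and for a tree of diameter six. At this accuracy diameter six is best possible, and the answer to their question is negative, unless $\mathrm{RP}=\mathrm{NP}$: for every tree of diameter at most five and every $\eps>0$, we achieve a factor $e^{\eps n}$ in randomised polynomial time. Finally, we prove that counting proper $q$-colourings of bipartite graphs is $\SAT$-equivalent for every $q\geq3$, settling a problem left open by Dyer, Goldberg, Greenhill and Jerrum. So the hexagon is already a $\SAT$-hard bipartite target.
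\end{abstract}

\maketitle

\section{Introduction}

Fix a graph $H$, whose vertices we call colours. A \emph{homomorphism} from a graph $G$ to $H$ colours the vertices of $G$ so that the ends of each edge receive colours that are adjacent in $H$. We write $Z_H(G)$ for the number of such homomorphisms, and study how well the following problem can be approximated.
\begin{description}
\item[Problem] $\nHom H$.
\item[Instance] A graph $G$ with $n$ vertices.
\item[Output] The number $Z_H(G)$.
\end{description}
Two problems serve as benchmarks under approximation-preserving (AP) reductions. One is $\SAT$, counting the satisfying assignments of a CNF formula, which is as hard as any problem in \#P. The other is $\BIS$, counting the independent sets of a bipartite graph, which is conjectured to be of intermediate complexity.

Let $J_q$ be the $q$-leaf star with each edge subdivided once. Goldberg and Jerrum~\cite{GJ} classified all trees $H$ for the version of the problem in which each vertex of $G$ comes with its own weight for each colour. That version is in FP for stars, is $\BIS$-equivalent for the other trees not containing $J_3$, and is $\SAT$-equivalent for trees containing $J_3$. They showed that the first two cases are unchanged without weights. In the third case they exhibited one tree, with 58 vertices and diameter 9, for which $\nHom H$ is $\SAT$-equivalent. This refuted Kelk's conjecture~\cite{Kelk} that no bipartite $H$ is so hard. They asked whether all trees containing $J_3$ behave in this way.

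We show that almost all do. Call a counting problem \emph{exponentially inapproximable} if, for some $c>0$, it is NP-hard to approximate within a factor $e^{cn}$. For problems in \#P this implies $\SAT$-equivalence. Theorem~\ref{thm:tripod} gives a general sufficient condition for a tree $H$ to make $\nHom H$ exponentially inapproximable. The condition holds for a $1-o(1)$ fraction of the labelled trees on $N$ vertices (Theorem~\ref{thm:random}). It also holds for a tree with 14 vertices, and for a tree of diameter six (Corollary~\ref{cor:small}).

In the other direction, say that a problem has a \emph{coarse approximation scheme} if, for every fixed $\eps>0$, a randomised polynomial-time algorithm approximates it within a factor $e^{\eps n}$ with probability at least $3/4$. No problem is both exponentially inapproximable and has such a scheme, unless $\mathrm{RP}=\mathrm{NP}$. Theorem~\ref{thm:easy} provides a scheme for every tree of diameter at most five, including every $J_q$, and for every spherically symmetric tree. Thus, if $\mathrm{RP}\neq\mathrm{NP}$, six is the least diameter of an exponentially inapproximable tree, and containing $J_3$ is not enough. Indeed, no subtree is enough, since every tree lies inside a spherically symmetric one.

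Our last result concerns the following problem, in which $q\geq3$ is fixed.
\begin{description}
\item[Problem] $\bqcol$.
\item[Instance] A bipartite graph $G$ with $n$ vertices.
\item[Output] The number of its proper $q$-colourings.
\end{description}
Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ} proved it $\BIS$-hard. Goldberg and Jerrum~\cite[Section~6]{GJ} used it as an upper bound for $\nHom{J_q}$, and reported that attempts to prove it $\SAT$-hard had failed. To our knowledge the question has stayed open. Theorem~\ref{thm:col} shows that the problem is exponentially inapproximable for every $q\geq3$, even on graphs of bounded degree. As a consequence, the six-vertex cycle is a counterexample to Kelk's conjecture. There is no smaller one, unless $\BIS$ is itself $\SAT$-hard (Corollary~\ref{cor:hex}).

We do not classify all trees. Also, a coarse scheme does not exclude an AP-reduction from $\SAT$ that enlarges instances polynomially, so the exact position of $\nHom{J_q}$ under AP-reductions remains open.

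\subsection{Previous work}

Galanis, Goldberg and Jerrum showed that $\nHom H$ is $\BIS$-hard for every connected loop-free $H$ that is not complete bipartite~\cite{GGJBIS}. They also classified the problem in which each vertex of $G$ has a list of allowed colours~\cite{GGJList}. Focke, Goldberg and \v{Z}ivn\'y~\cite{FGZ} classified, for $H$ of girth at least five, the problem in which chosen vertices of $G$ may be pinned to given colours. With pins, every tree containing $J_3$ is $\SAT$-hard. Their survey of the unpinned problem records no $\SAT$-hard trees beyond those of~\cite{GJ}. Our reduction for trees is a gap version of the reductions in~\cite{GJ,FGZ}. The idea of pinning a vertex with a gadget that one colour maximises comes from~\cite{DGGJ,Kelk,GJ}. What we add is a way to break all ties and then use pins to obtain further pins.

Goldberg and Jerrum~\cite{GJ} proved $\nHom{J_q}$ equivalent to the ferromagnetic $q$-state Potts model, for $q\geq3$. They had earlier proved that model $\BIS$-hard by using its mean-field first-order phase transition as a Boolean variable~\cite{GJPotts}. Galanis, \v{S}tefankovi\v{c}, Vigoda and Yang~\cite{GSVY} extended this $\BIS$-hardness to bounded degree, and deduced the same for bipartite colourings. Our proof of Theorem~\ref{thm:col} uses this phase transition too. The new point is that, combined with the phases of a complete bipartite graph, it produces frustration.

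On the algorithmic side, Liu and Yin~\cite{LY} recently approximated every efficiently computable log-supermodular sum on $d$ variables in time $\exp(\widetilde O(d^{1/3}))$. They optimise a sequential variational principle, due in another form to Hazan and Jaakkola~\cite{HJ}. Their method also estimates the logarithm of the sum within about $\eps d$, by a search of quasi-polynomial size. Lemma~\ref{lem:lsm} starts from the same principle and reaches polynomial time by using the conditioning argument of correlation rounding~\cite{RT,JKR}. Narang~\cite{Narang} obtained a polynomial-time factor $(1+\eps)^n$ for the hard-core model on regular bipartite graphs at sufficiently large fugacity.

\section{Preliminaries}

Graphs are simple and logarithms are natural. We write $\nb(v)$ for the neighbourhood of a vertex, $\deg(v)$ for its degree, and $[k]$ for $\{1,\dots,k\}$. Shannon entropy is denoted by $\Ent$, and $[\mathcal P]$ is the indicator of a statement $\mathcal P$. For the definition of an AP-reduction, see~\cite{DGGJ}.

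\begin{observation}
An exponentially inapproximable problem in \#P is $\SAT$-equivalent under AP-reductions.
\end{observation}

Indeed, an approximation oracle for it decides an NP-complete language with bounded error, and an NP oracle suffices to approximate $\SAT$. Conversely, all of \#P is AP-reducible to $\SAT$. See~\cite[Theorem~1]{DGGJ} and its proof.

Both hardness proofs start from the following fact~\cite{AK,CC}. There is a constant $\rho>0$ such that, given a cubic graph $\Gamma$ with $m$ vertices, it is NP-hard to estimate its independence number $\alpha(\Gamma)$ within additive error $\rho m$. Orient the edges of $\Gamma$ arbitrarily, and for $A,B,C\in\{0,1\}^{V(\Gamma)}$ let
\[
\Phi(A,B,C)=\sum_{v\in V(\Gamma)}B_v(A_v+C_v-1)-\sum_{(v,v')\in E(\Gamma)}C_vA_{v'}.
\]
The variables $B$ attract both $A$ and $C$, while $A$ and $C$ repel each other.

\begin{lemma}\label{lem:phi}
The maximum of $\Phi$ is $\alpha(\Gamma)$.
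\end{lemma}

\begin{proof}
Let $S=\{v\mid A_v=B_v=C_v=1\}$. Then $\Phi$ is at most $|S|$ minus the number of edges inside $S$, which is at most $\alpha(\Gamma)$. Equality holds when $A$, $B$ and $C$ all indicate the same maximum independent set.
\end{proof}

\section{Trees with a coarse approximation scheme}

A function $f$ on a product of finite chains is \emph{supermodular} if $f(x\vee y)+f(x\wedge y)\geq f(x)+f(y)$ for all $x,y$. A positive function is \emph{log-supermodular} if its logarithm is supermodular. We use two standard facts. Maximising a supermodular function over some coordinates leaves a supermodular function of the others. Also, a rational-valued supermodular function can be maximised in polynomial time, given an evaluation oracle~\cite{Schrijver}.

\subsection{Log-supermodular sums}

\begin{lemma}\label{lem:lsm}
Fix $\eps>0$. Given an evaluator for a log-supermodular $W\colon\{0,1\}^d\to\mathbb Q_{>0}$, a randomised algorithm can estimate $\log\sum_xW(x)$ within $\eps d$, with probability at least $3/4$, in time polynomial in $d$ and the evaluation time.
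\end{lemma}

\begin{proof}
We may assume that $d$ is large, and it suffices to achieve error $3\eps d$. Fix an integer $\lambda\geq1$ with $e^{-\lambda}\leq\eps$, and let $T=\lceil5\lambda^2/\eps^2\rceil$. Adding fewer than $T$ dummy variables, we may assume that $b=d/T$ is an integer.

First we regularise $W$. Round $\log W(x)$ to a multiple of $d^{-2}$, with error at most $d^{-2}$, and add $2d^{-2}\|x\|_1^2$. Call the result $f(x)$. It is within 3 of $\log W(x)$. It is supermodular, since for incomparable $x,y$ the added term contributes at least $4d^{-2}$ to the supermodular inequality. Now let
\[
g(x)=\max_y\big(f(y)-\lambda\|x-y\|_1\big),\qquad Z=\sum_xe^{g(x)}.
\]
The maximand is supermodular in $(x,y)$, so $g$ is supermodular and computable in polynomial time. It is $\lambda$-Lipschitz in Hamming distance, and
\[
\sum_xe^{f(x)}\leq Z\leq(1+e^{-\lambda})^d\sum_xe^{f(x)}.
\]
So it suffices to estimate $\log Z$ within $\eps d+O(\log d)$.

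Partition the coordinates uniformly at random into blocks $I_1,\dots,I_T$ of size $b$. For $p\in\{0,1/d,\dots,1\}^{I_t}$, let $Y_p$ be a vector of independent bits with means $p_i$. Put $g_T=g$, and for an assignment $x$ to the first $t-1$ blocks define
\begin{equation}\label{eq:rec}
g_{t-1}(x)=\max_p\big(\Ent(Y_p)+\Ex\,g_t(x,Y_p)\big).
\end{equation}
Every $g_t$ is $\lambda$-Lipschitz. By the Gibbs variational principle and induction, $g_t(x)\leq\log\sum_ye^{g(x,y)}$. In particular $g_0\leq\log Z$.

For a lower bound, let $X$ have law $e^{g}/Z$, and write $X_{<t}$ for its restriction to the first $t-1$ blocks. Let
\[
\Delta_t=\sum_{i\in I_t}\Ent(X_i\mid X_{<t})-\Ent(X_{I_t}\mid X_{<t}).
\]
This is the expected relative entropy of the conditional law of $X_{I_t}$ with respect to the product of its marginals. Marton's inequality~\cite{Marton} says that a law on $\{0,1\}^b$ with relative entropy $\Delta$ from a product law can be coupled to it with expected Hamming distance at most $\sqrt{b\Delta/2}$. In \eqref{eq:rec}, take $p$ to be the vector of conditional marginals, rounded to the grid. Rounding costs $O(\log d)$, so Jensen's inequality gives
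\[
\Ex\,g_{t-1}(X_{<t})\geq\Ent(X_{I_t}\mid X_{<t})+\Ex\,g_t(X_{<t+1})-\lambda\sqrt{b\Delta_t/2}-O(\log d).
\]
Sum over $t$, and use Cauchy--Schwarz and the identity $\Ent(X)+\Ex\,g(X)=\log Z$. We obtain
\[
g_0\geq\log Z-\lambda\sqrt{\tfrac d2\textstyle\sum_t\Delta_t}-O(\log d).
\]
For $j<d$, let $\eta_j$ be the average entropy of a random coordinate of $X$ given $j$ other random coordinates, and let $\eta_d=0$. This sequence is non-increasing. By the chain rule, the mean of $\Delta_t$ over partitions is at most $b(\eta_{(t-1)b}-\eta_{tb})$. Hence $\sum_t\Delta_t$ has mean at most $b$, and is at most $10b$ with probability at least $9/10$. In that case $g_0\geq\log Z-\eps d-O(\log d)$.

It remains to estimate $g_0$. Realise $Y_p$ as $([U_i\leq p_i])_{i\in I_t}$, where the $U_i$ are independent and uniform on $\{1/d,\dots,1\}$. For each $t$, draw $d^4$ such vectors $U$, once and for all. Define $\hat g_t$ by \eqref{eq:rec}, replacing the expectation by the sample mean and rounding the entropy of each bit to a multiple of $1/d$.

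The values of $g_t$ lie in an interval of length $\lambda d$, and there are $e^{O(d\log d)}$ triples $(t,x,p)$. By Hoeffding's inequality, with probability $1-o(1)$ every sample mean of $g_t(x,Y_p)$ is within 1 of its expectation. Induction then gives $|\hat g_0-g_0|\leq2T$.

For fixed $U$, the map $(x,p)\mapsto(x,Y_p)$ preserves $\vee$ and $\wedge$, and the entropy term is a sum of one-variable functions. So if $\hat g_t$ is supermodular, then so are the maximand defining $\hat g_{t-1}$ and $\hat g_{t-1}$ itself. Thus one value of $\hat g_{t-1}$ can be computed from polynomially many values of $\hat g_t$. All values are rationals of polynomial length, and the depth $T$ of the recursion is constant.
\end{proof}

\subsection{Shallow trees and symmetric trees}

Let $G$ be a connected bipartite graph with non-empty sides $U$ and $V$. Let $\gamma_1,\dots,\gamma_k$ be non-negative integers, not all zero. For $A\subseteq V$ define
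\[
Q(A)=\sum_{\tau\colon U\to[k]}\ \prod_{v\in A}\ \sum_{i=1}^k\gamma_i\,[\tau\equiv i\text{ on }\nb(v)].
\]
The next lemma is a hypergraph analogue of the FKG property of random-cluster models with external fields~\cite{BBCK}.

\begin{lemma}\label{lem:Q}
The function $Q$ is log-supermodular and computable in polynomial time.
\end{lemma}

\begin{proof}
Let $\mu(j)=\sum_i\gamma_i^j$, with $\mu(0)=k$. Then $Q(A)$ is the product of $\mu(|K\cap A|)$ over the components $K$ of $G[U\cup A]$. Let $v\in V\setminus A$, and suppose that the components meeting $\nb(v)$ contain $e_1,\dots,e_r$ vertices of $A$. Then
\[
\frac{Q(A\cup\{v\})}{Q(A)}=\frac{\mu(1+e_1+\dots+e_r)}{\mu(e_1)\cdots\mu(e_r)}.
\]
We must show that this ratio does not decrease when another vertex joins $A$. Such a change either leaves the list $(e_i)$ alone, or replaces some entries by one number exceeding their sum. Replacing two entries by their sum cannot decrease the ratio, because $\mu(e+e')\leq\mu(e)\mu(e')$. Nor can adding 1 to an entry, because $\mu(j+1)/\mu(j)$ is non-decreasing by Cauchy--Schwarz.
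\end{proof}

A tree is \emph{spherically symmetric} if it can be rooted so that the number of children of a vertex depends only on its depth.

\begin{theorem}\label{thm:easy}
If $H$ is a tree of diameter at most five, or a spherically symmetric tree, then $\nHom H$ has a coarse approximation scheme.
\end{theorem}

\begin{proof}
Stars can be handled exactly, so suppose that $H$ is not a star. We treat the components of $G$ separately, boosting success probabilities by taking medians. So we may assume that $G$ is large, connected and bipartite, with sides $U$ and $V$. There are two ways to match these sides with the sides of $H$. We estimate the number of homomorphisms of each kind, which is at least 1.

We shall write this number as the sum of $W_0(x)$ over those $x\in\{0,1\}^d$ that satisfy a list of implications $x_i\Rightarrow x_j$. Here $d=O(n)$, and $W_0$ is log-supermodular, computable in polynomial time, and at most $C^n$ for a fixed integer $C$. This suffices. Multiply $W_0$ by $2^{-d-n}C^{-n}$ for each violated implication. The result is log-supermodular, and its sum over all $x$ exceeds the required number by at most $2^{-n}$. So Lemma~\ref{lem:lsm} applies.

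Suppose first that $H$ has diameter at most five. Let $ww'$ be a middle edge of a longest path. Deleting it leaves two trees, rooted at $w$ and $w'$, each of height one or two. Suppose that $V$ is mapped to the side of $w$. Given a homomorphism, let $S\subseteq U$ and $A\subseteq V$ be the sets mapped to children and to grandchildren of $w$. Define $S'\subseteq V$ and $A'\subseteq U$ similarly for $w'$. All other vertices are mapped to $w$ or $w'$. These sets satisfy the implications
\[
v\in A\Rightarrow u\in S,\qquad u\in S\Rightarrow v\notin S',\qquad v\notin S'\Rightarrow u\notin A'
\]
for every edge $uv$ with $u\in U$ and $v\in V$.

Let $w$ have $k$ children, the $i$th of which has $\gamma_i$ children, and form $Q$ from these numbers. Form $k'$ and $Q'$ from $w'$, exchanging $U$ and $V$. Any four sets satisfying the implications have $A\cap S'=A'\cap S=\emptyset$, and arise from exactly
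\[
k^{|S|-|U|}Q(A)\cdot(k')^{|S'|-|V|}Q'(A')
\]
homomorphisms. (If $w$ has no grandchildren, fix $A=\emptyset$ and read $Q(\emptyset)=k^{|U|}$; likewise for $w'$.) As variables take the indicators of $A$, $S$, $V\setminus S'$ and $U\setminus A'$. Complementing all arguments of a function preserves log-supermodularity, so Lemma~\ref{lem:Q} shows that this weight has the required form.

Now suppose that $H$ is spherically symmetric of height $D$, and that vertices at depth $j-1$ have $k_j$ children. Let $U_j$ be the side of $G$ mapped to depths of the same parity as $j$, and let $S_j\subseteq U_j$ consist of the vertices mapped to depth at least $j$. The possible depth functions correspond bijectively to the sequences with $S_1=U_1$, $S_{D+1}=\emptyset$ and $\nb(S_{j+1})\subseteq S_j$ for all $j\in[D]$. The inclusions are implications between the indicators of $S_2,\dots,S_D$.

A homomorphism with a given depth function is specified by choosing, for each $j\in[D]$ and each component of $G[S_j\cup S_{j+1}]$, one of $k_j$ child subtrees for that component to enter. The number of choices is
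\[
\prod_{j=1}^Dk_j^{|S_j|-|U_j|}Q_j(S_{j+1}),
\]
where $Q_j$ is the function of Lemma~\ref{lem:Q} with $U=U_j$, $k=k_j$ and all $\gamma_i=1$. This too has the required form.
\end{proof}

\section{Inapproximability for almost every tree}

Throughout this section $H$ is a tree with at least one edge. We first describe which of its vertices can be singled out without weights. We then show that three such vertices, in different directions, are enough for hardness.

\subsection{Pinning}

A \emph{$k$-gadget} is a graph $F$ with $k$ distinct, ordered terminals. For $\bh\in V(H)^k$, let $F(\bh)$ count the homomorphisms from $F$ to $H$ that send the terminals to $\bh$. Gluing gadgets along their terminals multiplies these functions.

Two tuples are \emph{equivalent} if every gadget takes the same value on both. A set of tuples is \emph{exposed} if it is the set of maximisers of a gadget that is not identically zero. Such a set is a union of equivalence classes. A tuple is \emph{pinnable} if its equivalence class is exposed. In particular the empty tuple is pinnable.

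\begin{lemma}\label{lem:extend}
Let $\bh$ be a pinnable $k$-tuple, and let $F$ be a $(k+1)$-gadget such that $F(\bh,\cdot)$ is not identically zero. Then $(\bh,\xi)$ is pinnable for some colour $\xi$ that maximises $F(\bh,\xi)$.
\end{lemma}

\begin{proof}
Suppose that $F_1$ exposes a set $M$, and that $F_2$ is not identically zero on $M$. Gluing $F_2$ to sufficiently many copies of $F_1$ exposes the set of maximisers of $F_2$ on $M$. It follows that an inclusion-minimal exposed set is a single equivalence class.

Let $K$ be the class of $\bh$. Adding an isolated terminal shows that $K\times V(H)$ is exposed. Hence so is the set of maximisers of $F$ on $K\times V(H)$. Choose a minimal exposed subset $M'$ of the latter, exposed by $F'$, and choose $(\bh',\xi')\in M'$.

For each positive integer $r$, the function $\sum_\xi F'(\cdot,\xi)^r$ comes from a $k$-gadget, so it agrees at $\bh$ and $\bh'$. Letting $r\to\infty$ gives $\max_\xi F'(\bh,\xi)=\max_\xi F'(\bh',\xi)$. Therefore $M'$ contains a tuple $(\bh,\xi)$, and this tuple is as required.
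\end{proof}

Let $\deg_2(\xi)$ be the sum of the degrees of the neighbours of $\xi$. A pendant edge at a terminal of colour $\xi$ contributes a factor $\deg(\xi)$, and a pendant path of length two contributes $\deg_2(\xi)$. So some vertex of maximum degree is pinnable. Moreover, a pinnable tuple containing $a$ and $b$ can be extended in each of the following ways.
\begin{itemize}
\item[(P1)] Append some vertex of largest degree among the endpoints of the walks of a given length $\ell\geq1$ from $a$. (Use a path of length $\ell$, with many pendant edges at the new terminal.)
\item[(P2)] Append any given interior vertex of the path from $a$ to $b$. (Join the new terminal to the two old ones by paths of the appropriate lengths.)
\item[(P3)] Append some neighbour $\xi$ of $a$ that maximises $\deg(\xi)^i\deg_2(\xi)^j$, for given integers $i,j\geq0$.
\end{itemize}

\subsection{Three pinned directions}

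\begin{theorem}\label{thm:tripod}
Suppose that some pinnable tuple contains three non-leaf vertices that do not lie on a common path of $H$. Then $\nHom H$ is exponentially inapproximable, and hence $\SAT$-equivalent.
\end{theorem}

\begin{proof}
Let $w$ be the median of the three vertices, and let $x,y,z$ be its neighbours in their directions. None of $x,y,z$ is a leaf. By (P2), some pinnable tuple $\bh$ contains $w,x,y,z$. Write $\lambda(\xi)=\log\deg(\xi)$, so that $\lambda(x),\lambda(y),\lambda(z)\geq\log2$. Let $\Lambda=\max_\xi\lambda(\xi)/\log2$ and $K=4+4\Lambda$. Let $s$ be a large constant, to be fixed below.

Given an oriented cubic graph $\Gamma$ with $m$ vertices, we build a gadget $G_0$ with one terminal for each entry of $\bh$. These include terminals $t_w,t_x,t_y,t_z$ for $w,x,y,z$. For each $v\in V(\Gamma)$, add vertices $a_v,b_v,c_v$ adjacent to $t_w$. When the terminals are sent to $\bh$, these $3m$ vertices take colours in $\nb(w)$.

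A \emph{link} between two vertices is a new common neighbour. Suppose that the two vertices have colours $\xi,\xi'\in\nb(w)$. Since $H$ is a tree, the link has $\deg(\xi)$ possible colours if $\xi=\xi'$, and one otherwise. A \emph{$(J,\xi)$-bundle} consists of $\lfloor sJ/\lambda(\xi)\rfloor$ parallel links. Writing $o(v)\leq3$ for the out-degree of $v$, add the following bundles for all $v\in V(\Gamma)$ and $(v,v')\in E(\Gamma)$.
\[
\begin{array}{ll|ll|ll}
a_vb_v&(1,y)&a_vt_x&(K,x)&a_vt_y&(K,y)\\
b_vc_v&(1,z)&b_vt_y&(K,y)&b_vt_z&(K,z)\\
c_va_{v'}&(1,x)&c_vt_x&(K-o(v),x)&c_vt_z&(K-1,z)
\end{array}
\]
Let $\tau$ colour the $3m$ vertices from $\nb(w)$. Let $\mathcal E(\tau)$ be the sum of $J\lambda(\xi')/\lambda(\xi)$ over all $(J,\xi)$-bundles whose ends have a common colour $\xi'$. Then $\tau$ has $\exp(s\mathcal E(\tau)+O(m))$ extensions, with an implied constant independent of $s$.

Each of the $3m$ vertices lies in at most four bundles from the first column, and each such bundle contributes between $0$ and $\Lambda$. Give $a_v$, $b_v$ and $c_v$ the lists $\{x,y\}$, $\{y,z\}$ and $\{x,z\}$, respectively. Moving a vertex into its list gains at least $K-3$ and loses at most $4\Lambda$. So every maximiser of $\mathcal E$ respects the lists.

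For a colouring that respects the lists, put $A_v=[\tau(a_v)=y]$, $B_v=[\tau(b_v)=y]$ and $C_v=[\tau(c_v)=x]$. Then
\begin{align*}
\mathcal E(\tau)&=\sum_v\big(A_vB_v+(1-B_v)(1-C_v)+3K-o(v)C_v-(1-C_v)\big)+\sum_{(v,v')}C_v(1-A_{v'})\\
&=3Km+\Phi(A,B,C).
\end{align*}
There are $e^{O(m)}$ colourings $\tau$. By Lemma~\ref{lem:phi}, we can therefore fix $s$ so that
\[
\big|\log G_0(\bh)-s(3Km+\alpha(\Gamma))\big|\leq\rho sm/4 .
\]

Finally, let $F$ expose the class of $\bh$, and form $G$ by gluing $r$ copies of $F$ to $G_0$. Then $Z_H(G)=\sum_{\bh'}F(\bh')^rG_0(\bh')$. Since $G_0(\bh)\geq1$ and $G_0(\bh')\leq e^{O(m)}$ for all $\bh'$, some $r=O(m)$ makes the tuples outside the class contribute at most $F(\bh)^r$ in total. Hence
\[
\log Z_H(G)=r\log F(\bh)+\log G_0(\bh)+O(1).
\]
The graph $G$ has $n=O(m)$ vertices. So, for a small enough $c>0$ and all large $m$, an approximation to $Z_H(G)$ within a factor $e^{cn}$ determines $\alpha(\Gamma)$ within $\rho m$.
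\end{proof}

\begin{corollary}\label{cor:small}
The problem $\nHom H$ is exponentially inapproximable for a tree with 14 vertices, and for a tree with 15 vertices and diameter six.
\end{corollary}

\begin{proof}
For the first tree, take paths $wx$, $wyy'$ and $wzz'z''$. Attach two leaves to $x$, two to $y'$ and three to $z''$. We can pin $z''$, the only vertex of degree four, and then $w$, by (P1) with $\ell=3$. The colours $x,y,z$ have degrees $3,2,2$, and their values of $\deg_2$ are $5,6,5$. So (P3) pins $x$ and then $y$. Apply Theorem~\ref{thm:tripod} to $x,y,z''$.

For the second tree, take paths $wx$, $wyy'$ and $wzz'$. Attach three leaves to $x$, three to $y'$, one to $z$ and two to $z'$. The vertices of maximum degree are $x$ and $y'$, which are at distance three. We can pin one of them, then the other by (P1), then $w$ by (P2). The values of $\deg\cdot\deg_2^2$ at $x,y,z$ are $144,98,147$, so (P3) pins $z$. Apply Theorem~\ref{thm:tripod} to $x,y',z$.
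\end{proof}

\subsection{Random trees}

Let $H$ be uniform among the $N^{N-2}$ trees on $[N]$. Put $L=\lceil\log^2N\rceil$ and $D=\lceil\frac23\log N/\log\log N\rceil$, so that $D!=N^{2/3+o(1)}$. The enumeration formulas used below can be found in~\cite{Moon}.

\begin{lemma}\label{lem:random}
With probability $1-o(1)$, all of the following hold.
\begin{itemize}
\item[(a)] Each side of $H$ contains a vertex of degree greater than $D$.
\item[(b)] Any two vertices of degree greater than $D$ are at distance at least $L$.
\item[(c)] Every path with $L$ vertices has an interior vertex of degree three whose neighbours on the path have degree two and whose other neighbour has degree three.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The graph $K_{k,N-k}$ has $k^{N-k-1}(N-k)^{k-1}$ spanning trees. Let $\theta=k/N\leq1/4$. Since $\binom Nk\leq\theta^{-k}(1-\theta)^{k-N}$, the probability that $H$ has a side of size $k$ is at most
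\[
\frac1{\theta(1-\theta)}\Big(\frac\theta{1-\theta}\Big)^{N-2k}\leq2N\,3^{-N/2}.
\]
So we may condition on a bipartition in which both sides have size at least $N/4$. On a side of size $k$, the numbers $\deg(v)-1$ are then distributed as the loads when $N-k-1$ balls are thrown into $k$ bins. The maximum load is $(1+o(1))\log N/\log\log N$ with probability $1-o(1)$~\cite{RS}, and this exceeds $D$.

(b) A given labelled tree with $j$ vertices is a subgraph of $H$ with probability $jN^{1-j}$. A violating pair at distance $\ell<L$ yields a path of length $\ell$ with $D$ further edges at each end. This subtree has $j=\ell+1+2D$ vertices, and there are at most $N^j/(D!)^2$ candidates for it. So the expected number of violating pairs is at most $L(L+2D)N/(D!)^2=o(1)$.

(c) Fix a labelled path $P$ with $L$ vertices. The trees containing $P$ correspond to the forests on $[N]$ rooted at the vertices of $P$. Whether $P$ violates (c) depends only on the shapes of the $L$ rooted trees.

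Let $\pi$ be the probability of a violation when these are independent Galton--Watson trees with Poisson$(1)$ offspring. Choose $\lfloor(L-2)/3\rfloor$ disjoint triples of consecutive interior vertices of $P$. Independently for each triple, with probability $e^{-4}/2$, the outer roots are childless and the middle root has exactly one child, which has exactly two children. Hence $\pi\leq e^{-\Omega(L)}$.

An ordered forest with $N$ vertices and child counts $c_v$ has Galton--Watson probability $e^{-N}/\prod_vc_v!$. Its non-root vertices can be labelled in $(N-L)!$ ways, and each labelled forest has $\prod_vc_v!$ orderings. So $P$ is a violating path in at most $(N-L)!\,e^N\pi$ trees. Summing over at most $N!/(N-L)!$ paths, the probability that (c) fails is at most $N!\,e^NN^{2-N}\pi=O(N^{5/2})\pi=o(1)$.
\end{proof}

\begin{theorem}\label{thm:random}
For a $1-o(1)$ fraction of the trees $H$ on $[N]$, the problem $\nHom H$ is exponentially inapproximable, and hence $\SAT$-equivalent.
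\end{theorem}

\begin{proof}
Let $H$ satisfy Lemma~\ref{lem:random}, with $N$ large. Pin a vertex $a$ of maximum degree. By (P1) with an odd $\ell\geq N$, pin a vertex $b$ of largest degree on the other side. By (a) and (b), the path from $a$ to $b$ has more than $L$ vertices, so it has an interior vertex $w$ as in (c). Pin $w$ by (P2). Its neighbour $z$ off the path is its only neighbour of largest degree, so (P1) pins $z$. The non-leaves $a,b,z$ do not lie on a common path, and Theorem~\ref{thm:tripod} applies.
\end{proof}

\section{Proper colourings of bipartite graphs}

Fix $q\geq3$. The colours are now symmetric, so none of them can be pinned. Instead we represent the bits of $\Phi$ by phases that are invariant under permuting the colours. The bit $A_v$ records whether a large block of vertices on the left has a majority colour. The bit $B_v$ records the same for a block on the right. The bit $C_v$ records whether a complete bipartite graph uses one colour or two on its left side. Raising $C_v$ dilutes the colours on the left and concentrates those on the right. This is why it can repel $A$ while attracting $B$.

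We begin with the interactions that a bipartite graph can simulate.

\begin{lemma}\label{lem:path}
For every real $J\neq0$ and every $\delta>0$ there is a bipartite graph with two non-adjacent terminals, on the same side if $J>0$ and on opposite sides if $J<0$, with the following property. The number of proper $q$-colourings giving the terminals colours $i$ and $j$ is $\kappa\exp(J'[i=j])$, where $\kappa$ is a positive integer and $|J'-J|\leq\delta$.
\end{lemma}

\begin{proof}
For a path of length $\ell\geq2$, the number of colourings is
\[
\frac{(q-1)^\ell+(-1)^\ell(q[i=j]-1)}{q}=\kappa_\ell\exp(J_\ell[i=j]).
\]
Here $J_\ell$ has sign $(-1)^\ell$ and tends to zero. Take $\lfloor J/J_\ell\rfloor$ such paths in parallel, with $\ell$ large and of the appropriate parity.
\end{proof}

Next we describe the phases. Probability distributions on $[q]$ are viewed as vectors. Let $u$ be the uniform distribution and $e_i$ the point mass at $i$. Set
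\[
t=\frac{q-2}{q-1},\qquad\beta=\frac{2\log(q-1)}{t},\qquad\theta=\frac{\log2}{\log(1/t)}.
\]
We use the known description of the Curie--Weiss--Potts model at its critical point~\cite{EW,CET}: the function
\[
\varphi(p)=\Ent(p)+\tfrac\beta2\|p\|_2^2
\]
is maximised exactly at $u$ and at the $q$ points $u+t(e_i-u)$.

Now let $l$ and $r$ be distributions with disjoint supports, where the support of $l$ has size $k$. Then $\Ent(l)+\theta\Ent(r)\leq\log k+\theta\log(q-k)$. The right-hand side is strictly concave in $k$, and by the choice of $\theta$ it has the same value at $k=1$ and $k=2$. So the left-hand side is maximised exactly when $l$ is uniform on a set $S$ of size one or two, and $r$ is uniform on $[q]\setminus S$.

A \emph{state} is a quadruple $s=(a,b,l,r)$ of distributions with $\ip lr=0$. The states form a compact set. Let
\[
f(s)=\varphi(a)+\varphi(b)+\Ent(l)+\theta\Ent(r),
\]
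let $f^*$ be its maximum, and call its maximisers \emph{pure}. Write $\bar a=(a-u)/t$ and $\bar b=(b-u)/t$. A pure state has $\bar a=A(e_i-u)$, $\bar b=B(e_j-u)$ and $|S|=1+C$, for some colours $i,j$ and bits $A,B,C$. All such choices occur.

Given an oriented cubic graph $\Gamma$ with $m$ vertices, and a state $s_v$ for each vertex, define
\begin{align*}
\Psi={}&\sum_v\Big(-q\ip{\bar a_v}{\bar b_v}+(q-1)(q-2)\ip{\bar b_v}{r_v}-2\|\bar b_v\|_2^2\Big)\\
&+\sum_{(v,v')\in E(\Gamma)}\Big(2\ip{\bar a_{v'}}{l_v}-2\|\bar a_{v'}\|_2^2\Big),
\end{align*}
and let $\mathcal F=\sum_vf(s_v)+\eps\Psi$.

\begin{lemma}\label{lem:mean}
For all sufficiently small $\eps>0$, depending only on $q$,
\[
0\leq\max\mathcal F-mf^*-\eps\alpha(\Gamma)\leq\eps\rho m/4 .
\]
\end{lemma}

\begin{proof}
Suppose first that all states are pure. Using $\|e_i-u\|_2^2=1-1/q$, we find
\begin{align*}
-q\ip{\bar a_v}{\bar b_v}&=A_vB_v(1-q[i_v=j_v])\leq A_vB_v,\\
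(q-1)(q-2)\ip{\bar b_v}{r_v}-2\|\bar b_v\|_2^2&=B_v\big((q-1)(q-2)r_v(j_v)-(q-1)\big)\leq B_v(C_v-1),\\
2\ip{\bar a_{v'}}{l_v}-2\|\bar a_{v'}\|_2^2&=2A_{v'}\big(l_v(i_{v'})-1\big)\leq-C_vA_{v'}.
\end{align*}
The last two lines use $r_v(j)\leq1/(q-1-C_v)$ and $l_v(i)\leq1/(1+C_v)$. Thus $\Psi\leq\Phi(A,B,C)$. For any values of the bits, all these inequalities are tight if we take $i_v=1$, $j_v=q$ and $S_v=\{1,\dots,1+C_v\}$ for every $v$. By Lemma~\ref{lem:phi}, the maximum of $\mathcal F$ over pure states is $mf^*+\eps\alpha(\Gamma)$.

Since $\Gamma$ is cubic, $\Psi$ is $L$-Lipschitz in each $s_v$, for some $L$ depending only on $q$. By compactness there is $\gamma>0$ such that $f(s)\leq f^*-\gamma$ whenever $s$ is at distance at least $\rho/(4L)$ from every pure state. Let $\eps$ be so small that $\eps L$ times the diameter of the state space is at most $\gamma$.

Move the states, one at a time, to nearest pure states. A move of length at least $\rho/(4L)$ does not decrease $\mathcal F$. A shorter move decreases it by at most $\eps\rho/4$. This proves the upper bound.
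\end{proof}

\begin{theorem}\label{thm:col}
For every $q\geq3$, the problem $\bqcol$ is exponentially inapproximable, even on graphs whose degrees are bounded by a constant depending on $q$. In particular, it is $\SAT$-equivalent.
\end{theorem}

\begin{proof}
Fix $\eps$ as in Lemma~\ref{lem:mean}, and also so small that $6\eps/t^2<\beta/2$. Let $M$ be a large constant, to be fixed below. For each vertex $v$ of $\Gamma$, create four \emph{blocks} of vertices, one for each of $a_v,b_v,l_v,r_v$. The first three have size $M$ and the last has size $\lfloor\theta M\rfloor$. Put the $a$- and $l$-blocks on the left, and the $b$- and $r$-blocks on the right. Join the $l_v$-block completely to the $r_v$-block.

A colouring of the blocks gives each block $X$ an empirical distribution $p_X$. The colouring is proper if and only if, for every $v$, the four distributions form a state. Since $\ip pu=1/q$ for every distribution $p$, and $\Gamma$ has $3m/2$ edges, expanding $\mathcal F$ gives
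\[
\mathcal F=c_0m+\sum_v\big(\Ent(a_v)+\Ent(b_v)+\Ent(l_v)+\theta\Ent(r_v)\big)+\sum_{\{X,Y\}}J_{XY}\ip{p_X}{p_Y}.
\]
Here $c_0$ depends only on $q$ and $\eps$, and the last sum has $O(m)$ terms. Its coefficients are negative for the pairs $\{a_v,b_v\}$. They are positive for the pairs $\{b_v,r_v\}$ and $\{a_{v'},l_v\}$, and also, by the choice of $\eps$, when $X=Y$ is an $a$- or $b$-block. There are no other terms. So negative coefficients join opposite sides, and positive coefficients stay within one side.

For each term and each ordered pair $(x,y)\in X\times Y$ with $x\neq y$, attach to $x$ and $y$ a new copy of the graph from Lemma~\ref{lem:path}, with
\[
J=\frac{MJ_{XY}}{|X||Y|}\quad\text{and}\quad\delta=M^{-2}.
\]
The resulting graph $G$ is bipartite. Let $Z$ be its number of proper $q$-colourings, and let $\kappa^*$ be the product of the integers $\kappa$ over all attached copies. A proper colouring of the blocks has
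\[
\kappa^*\exp\Big(M\sum_{\{X,Y\}}J_{XY}\ip{p_X}{p_Y}+O(m)\Big)
\]
extensions to $G$. The error accounts for $\delta$ and for the omitted pairs $x=y$. Here and in the next paragraph, implied constants are independent of $M$ and $\Gamma$.

A block $X$ has at most $(|X|+1)^q$ possible empirical distributions. Each such distribution $p$ arises from $\exp(|X|\Ent(p)+O(\log M))$ colourings. By rounding within supports, every state is within $O(1/M)$ of an attainable state, and rounding all the states changes $\mathcal F$ by $O(m\log M/M)$. Therefore
\[
\log(Z/\kappa^*)=M(\max\mathcal F-c_0m)+O(m\log M).
\]

Fix $M$ so that the error term is at most $M\eps\rho m/4$. By Lemma~\ref{lem:mean},
\[
\big|\log(Z/\kappa^*)-M(f^*-c_0)m-M\eps\alpha(\Gamma)\big|\leq M\eps\rho m/2 .
\]
All block sizes and attached graphs now depend only on $q$. So $G$ has bounded degree and $n=O(m)$ vertices, and both $G$ and $\kappa^*$ can be computed in polynomial time. For a small enough $c>0$, an approximation to $Z$ within a factor $e^{cn}$ determines $\alpha(\Gamma)$ within $\rho m$.
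\end{proof}

\begin{corollary}\label{cor:hex}
The problem $\nHom{C_6}$ is exponentially inapproximable, and hence $\SAT$-equivalent. For every other connected bipartite graph $H$ with at most six vertices, $\nHom H$ is AP-reducible to $\BIS$.
\end{corollary}

\begin{proof}
The cycle $C_6$ is the categorical product $K_3\times K_2$. So if $G$ is bipartite with $k$ components, then $Z_{C_6}(G)$ is $2^k$ times the number of proper 3-colourings of $G$, and Theorem~\ref{thm:col} applies.

Among bipartite graphs, the excluded induced subgraphs for bipartite permutation graphs are the cycles of length at least six and three graphs with seven vertices (see~\cite{GGJList}). So every other $H$ in the statement is a bipartite permutation graph. For such graphs, even the problem with lists is AP-reducible to $\BIS$~\cite{GGJList}.
\end{proof}

\end{document}
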